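\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Floquet isospectral lattice potentials]{Floquet isospectral lattice potentials:\\ Non-rigidity and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Floquet rigidity fails for real non-separable periodic potentials on $\Z^d$ in every dimension $d\geq2$. There are arbitrarily large families of potentials, with pairwise coprime periods and no vanishing Fourier coefficient, that share their Bloch variety at every coupling although no two are related by an affine map of the lattice. We then classify, without genericity assumptions, the potentials that are Floquet isospectral for all translation-invariant hopping terms. Up to translation, they are related by two explicit switchings. This solves the inverse Floquet problem for the fractional lattice Laplacians completely. We also obtain a continuum of limit-periodic hulls with one density of states.
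\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent Let $d\geq2$, let $\Gamma\subseteq\Z^d$ be a subgroup of finite index $N$, and put $Q=\Z^d/\Gamma$. Unless stated otherwise, a potential is a $\Gamma$-periodic function $V\colon\Z^d\to\R$. It has periods $q_1,\ldots,q_d$ if $\Gamma=q_1\Z\oplus\cdots\oplus q_d\Z$. We write $e(t)=e^{2\pi it}$ and $\T^d=\R^d/\Z^d$, and we identify the dual of $Q$ with $G=\{a\in\T^d\mid e(a\cdot x)=1\text{ for all }x\in\Gamma\}$. Thus
\[
V(x)=\sum_{a\in G}\widehat V(a)e(a\cdot x).
\]
We call $V$ nondegenerate if no coefficient $\widehat V(a)$ vanishes. A nondegenerate potential with periods $q_i\geq2$ is not a sum of functions that each omit a coordinate. In particular, it is not separable.

\begin{defn}
Let $M_V=(\widehat V(a-b))_{a,b\in G}$. The Floquet polynomial of $V$ is
\[
P_V(z)=\det\bigl(\diag(z_a)_{a\in G}+M_V\bigr).
\]
\end{defn}

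The coefficients of $P_V$ are the principal minors of the Hermitian matrix $M_V$. A hopping is a continuous function $\varepsilon\colon\T^d\to\R$, and $T_\varepsilon$ denotes the corresponding Fourier multiplier on $\ell^2(\Z^d)$. The nearest-neighbor Laplacian $-\Delta$ belongs to $\varepsilon_0(k)=\sum_i(2-2\cos2\pi k_i)$, and $(-\Delta)^s$ belongs to $\varepsilon_0^s$. On Bloch functions of quasimomentum $k$, the operator $T_\varepsilon+V$ acts in the basis $e((k+a)\cdot x)$ by
\[
H_V(k)=\diag(\varepsilon(k+a))_{a\in G}+M_V.
\]
Its density of states is the measure $\phi\mapsto N^{-1}\int_{\T^d}\tr\phi(H_V(k))\,dk$.

\begin{defn}
Potentials $V$ and $W$ are Floquet isospectral for $T_\varepsilon$ if $H_V(k)$ and $H_W(k)$ have the same characteristic polynomial for every $k$.
\end{defn}

For $-\Delta$, such potentials have the same Bloch variety. The potentials $V(\pm x+x_0)$ are always Floquet isospectral to $V$, and the rigidity problem asks when there are no others. It goes back to the work of Eskin, Ralston, and Trubowitz~\cite{ERT84} on $\R^d$; see~\cite{Kuc16} for a survey. Separable potentials inherit the non-uniqueness of dimension one, so the problem concerns the non-separable ones.

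On $\Z^d$, Kappeler~\cite{Kap88} bounded the size of isospectral sets and studied generic and separable potentials. Gieseker, Kn\"orrer, and Trubowitz~\cite{GKT93} proved that a generic potential is determined up to the obvious symmetries when $d=2$ and the periods are distinct odd primes. Liu~\cite{Liu24} showed that separability is spectrally determined for $d\geq3$ and pairwise coprime periods. Recent counterexamples to rigidity either use complex potentials~\cite{CFK26} or concern a single energy~\cite{BFL26}. These results leave open whether the entire Bloch variety determines every real non-separable potential. The following operations show that it does not.

\begin{defn}\label{def:switch}
Let $\Gamma\subseteq L\subseteq\Z^d$ be a subgroup, and let $V$ be constant on each coset of $L$ other than $L$ itself. A switching along $L$ leaves $V$ unchanged outside $L$ and changes it on $L$ in one of two ways.
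\begin{enumerate}
\item A reflection switching replaces $V(x)$ by $V(-x)$.
\item A cotangent switching applies if, for $x\in L$,
\[
V(x)=\beta+\gamma\cot\pi(\theta+\ell(x)),
\]
where $\ell\colon L/\Gamma\to\R/\Z$ is a homomorphism with image of order $n$, and where $\beta,\gamma,\theta\in\R$ with $n\theta\notin\Z$. It replaces $\ell$ by $u\ell$ for an integer $u$ coprime to $n$.
\end{enumerate}
\end{defn}

The reflection switching along $L=\Z^d$ is the inversion $V(x)\mapsto V(-x)$. We write $2Q=\{2q\mid q\in Q\}$. The hull of a bounded function on $\Z^d$ is the uniform closure of the set of its translates, and a function is limit-periodic if it is a uniform limit of periodic ones. Our main results are the next two theorems.

\begin{thm}\label{thm:families}
The following examples exist. Each has the stated spectral property for $-\Delta$ and for every other $T_\varepsilon$, and keeps it when all its potentials are multiplied by the same real number.
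\begin{enumerate}
\item For every $\Gamma$ with $|2Q|\geq4$, two nondegenerate Floquet isospectral potentials that are not related by translation and inversion.
\item For all pairwise coprime $p_1,\ldots,p_d\geq2$ and $m\geq1$, a family of $2^{m-1}$ nondegenerate Floquet isospectral potentials with periods $p_1^m,\ldots,p_d^m$, no two of which are related by an affine automorphism of $\Z^d$.
\item A continuum of real limit-periodic potentials with the same density of states, no two of whose hulls are related by an element of $\mathrm{GL}_d(\Z)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:main}
For $\Gamma$-periodic potentials $V$ and $W$, the following conditions are equivalent:
\begin{enumerate}
\item\label{c:all} $V$ and $W$ are Floquet isospectral for every $T_\varepsilon$,
\item\label{c:dos} $T_\varepsilon+V$ and $T_\varepsilon+W$ have the same density of states for every real even trigonometric polynomial $\varepsilon$,
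\item\label{c:pull} for every surjective homomorphism $\Pi\colon\Z^D\to\Z^d$, the $\Pi^{-1}(\Gamma)$-periodic potentials $V\circ\Pi$ and $W\circ\Pi$ are Floquet isospectral for $-\Delta$ on $\Z^D$,
\item\label{c:frac} $V$ and $W$ are Floquet isospectral for $(-\Delta)^s$ for some $s\in(0,1)$,
\item\label{c:poly} $P_V=P_W$,
\item\label{c:switch} $W$ arises from $V$ by finitely many translations and switchings.
\end{enumerate}
\end{thm}

\begin{defn}
Potentials that satisfy these conditions are called switching equivalent.
\end{defn}

\begin{cor}\label{cor:count}
Up to translation, at most $\varphi(N)$ potentials are switching equivalent to a given one, where $\varphi$ is Euler's function. The bound is attained whenever $Q$ is cyclic. Switching equivalence reduces to translation and inversion if and only if $|2Q|\leq3$.
\end{cor}

These results concern the lattice and do not settle the rigidity problem for smooth potentials on $\R^d$. For $-\Delta$ alone in a fixed dimension, we disprove rigidity but do not classify all isospectral pairs.

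The proof of Theorem~\ref{thm:main} occupies Sections~\ref{sec:hoppings} to~\ref{sec:switchings}, and the remaining statements are derived in Section~\ref{sec:families}. The only substantial external input is a theorem of Loewy~\cite{Loe86} on principal minors, quoted as Theorem~\ref{thm:loewy}. The role of off-diagonal blocks of rank one in that problem was recognized in~\cite{HL84}. Chatterjee, Ghosh, Gurjar, and Raj~\cite{CGGR24} showed that irreducible matrices with equal principal minors are linked by partial transpositions across such blocks. The intermediate matrices there need not come from potentials, and we do not use their theorem.

Both switchings have precursors. For the nearest-neighbor Laplacian in dimension one, reflection switching is an instance of the classical reversal identity for traces of products of $2\times2$ matrices; compare~\cite{Hor72}. For $L=\Z^d$, the cotangent potentials are the Maryland models with rational frequencies, and their insensitivity to the frequency is implicit in the exact solutions of~\cite{GFP82,FP84,Sim85}. Theorem~\ref{thm:main} shows that no third mechanism works for all hoppings.

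Figure~\ref{fig:example} shows a reflection switching along $L=\{x\mid x_1+2x_2\equiv0\bmod5\}$. The two potentials are not congruent. An isometry of $\Z^2$ between them would preserve the sites of value $3$ and those of value $1$. Its linear part would then preserve the form $x_1+2x_2$ modulo $5$, so it would be a translation by a period.

\begin{figure}[ht]
\[
\begin{array}{|ccccc|}\hline
3&1&0&0&0\\
0&0&0&2&1\\
0&0&1&0&0\\
1&0&0&0&0\\
0&0&0&1&0\\\hline
\end{array}
\qquad\qquad
\begin{array}{|ccccc|}\hline
3&1&0&0&0\\
0&0&0&0&1\\
0&0&1&0&0\\
1&0&0&0&0\\
0&0&2&1&0\\\hline
\end{array}
\]
\caption{Period cells of two Floquet isospectral potentials on $\Z^2$. The columns are $x_1=0,\ldots,4$ and the rows are $x_2=0,\ldots,4$.}\label{fig:example}
\end{figure}

\section{Hoppings}\label{sec:hoppings}

\noindent This section proves the equivalence of conditions (\ref{c:all}) to (\ref{c:poly}) of Theorem~\ref{thm:main}. Since
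\[
\det(H_V(k)-E)=P_V\bigl((\varepsilon(k+a)-E)_{a\in G}\bigr),
\]
condition (\ref{c:poly}) implies (\ref{c:all}), and hence (\ref{c:dos}) and (\ref{c:frac}). If $\Pi$ is surjective, then its transpose identifies $G$ with the dual of $\Z^D/\Pi^{-1}(\Gamma)$, and $M_{V\circ\Pi}=M_V$. So (\ref{c:poly}) also implies (\ref{c:pull}). Three converses remain.

\begin{prop}
Condition (\ref{c:dos}) implies $P_V=P_W$.
\end{prop}

\begin{proof}
For $m\geq1$, let
\[
R_m(z)=\tr(\diag(z)+M_V)^m-\tr(\diag(z)+M_W)^m.
\]
A translation of the index set $G$ preserves $M_V$ and $M_W$, and negation transposes them. Hence $R_m$ is invariant under both kinds of permutation of its variables. By assumption,
\begin{equation}\label{eq:moments}
\int_{\T^d}R_m\bigl((\varepsilon(k+a))_{a\in G}\bigr)\,dk=0
\end{equation}
for real even trigonometric polynomials $\varepsilon$. In particular, $R_m(0)=0$. Every bounded real even measurable function is an almost everywhere limit of a uniformly bounded sequence of such polynomials, namely a subsequence of its Fej\'er means. So (\ref{eq:moments}) holds for these functions too.

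Choose a small ball $B\subset\T^d$ for which the $2N$ sets $\pm(B+a)$ with $a\in G$ are disjoint. Given $z\in\R^G$, let $\varepsilon=z_a$ on $\pm(B+a)$ and $\varepsilon=0$ elsewhere. The integral in (\ref{eq:moments}) is then $2N\operatorname{vol}(B)R_m(z)$. Thus every $R_m$ vanishes, and Newton's identities give $P_V=P_W$.
\end{proof}

\begin{prop}
Condition (\ref{c:pull}) implies $P_V=P_W$.
\end{prop}

\begin{proof}
Take $D=d+2N$. Let $\Pi$ map the first $d$ basis vectors to the standard basis of $\Z^d$, and map two further basis vectors to a representative of each $q\in Q$. Fix the first $d$ coordinates of the quasimomentum. The hopping term on the diagonal at $a\in G$ then equals
\[
c_a-2\re\sum_{q\in Q}w_q\,e(a\cdot q),
\]
where $c_a$ is fixed and $w_q=e(k_i)+e(k_j)$ for the two indices $i,j$ assigned to $q$. The numbers $w_q$ range independently over the disc of radius $2$. By Fourier inversion on $G$, the resulting diagonals contain an open subset of $\R^G$. On this set, $P_V=P_W$.
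\end{proof}

\begin{prop}
Condition (\ref{c:frac}) implies $P_V=P_W$.
\end{prop}

\begin{proof}
Put $z_a(k)=\varepsilon_0(k+a)^s$. It suffices to show that a real polynomial $R$ of degree at most one in each variable is zero if $R(z(k))$ vanishes identically. We use induction on the number of variables that occur in $R$, the case of constants being trivial.

Write $R=R_0+z_bR_1$, where $z_b$ occurs in $R$ but not in $R_0$ or $R_1$, and put $F_i(k)=R_i(z(k))$. Both functions are real analytic on $\T^d\setminus\{-a\mid a\in G,\ a\neq b\}$. This set contains $-b$, and it is connected because $d\geq2$. Suppose that $F_1\neq0$. Then there is a vector $v\neq0$ with $F_1(-b+tv)\neq0$ for all small $t\neq0$, and
\[
\varepsilon_0(tv)^s=-F_0(-b+tv)/F_1(-b+tv).
\]
The right-hand side is meromorphic at $t=0$ and positive on both sides of $0$, so its order is an even integer. The left-hand side is asymptotic to a positive multiple of $|t|^{2s}$ with $0<2s<2$, a contradiction. Hence $F_1=F_0=0$, and $R_1=R_0=0$ by induction.
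\end{proof}

\section{Cuts}\label{sec:cuts}

\noindent From now on, $G$ may be any finite abelian group. A function $f\colon G\to\C$ is Hermitian if $f(-a)=\overline{f(a)}$, and all functions on groups in this section are assumed to be Hermitian. We put $M_f=(f(a-b))_{a,b\in G}$, so that $M_{\bar f}=M_f^T$. The submatrix with rows $X$ and columns $Y$ is denoted by $M_f[X,Y]$, and $M_f[X]=M_f[X,X]$.

We write $f\approx g$ if $\det M_f[X]=\det M_g[X]$ for all $X\subseteq G$. The minors of order at most three then give $f(0)=g(0)$, $|f|=|g|$, and
\begin{equation}\label{eq:triangle}
\re\bigl(f(a-b)f(b-c)f(c-a)\bigr)=\re\bigl(g(a-b)g(b-c)g(c-a)\bigr).
\end{equation}
A twist of $f$ is a product $\chi f$ with a character $\chi$ of $G$. Twisting conjugates $M_f$ by a diagonal matrix, so it preserves principal minors and ranks of submatrices. We call $f$ connected if its support generates $G$, that is, if $M_f$ is irreducible.

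\begin{defn}
A cut of a Hermitian matrix $M$ with index set $I$ is a subset $X\subset I$ such that $2\leq|X|\leq|I|-2$ and $\rk M[I\setminus X,X]\leq1$.
\end{defn}

We need the following theorem only for Hermitian matrices, and state it in that case.

\begin{thm}[Loewy~\cite{Loe86}]\label{thm:loewy}
Let $M$ and $M'$ be Hermitian matrices of order at least $4$ with equal corresponding principal minors. If $M$ is irreducible and has no cut, then $M'$ or its transpose equals $DMD^{-1}$ for an invertible diagonal matrix $D$.
\end{thm}

Two kinds of functions produce cuts.

\begin{defn}
Let $K\subseteq G$ be a subgroup. We call $f$ split along $K$ if $f(t+\kappa)=f(t)$ whenever $t\notin K$ and $\kappa\in K$. Its quotient $f_K$ on $G/K$ is given by $f_K(0)=0$ and $f_K(t+K)=f(t)$ for $t\notin K$.

We call $f$ geometric with data $(y,c,\zeta)$ if $y\in G$ has order $n\geq3$, $c\neq0$, $|\zeta|=1$, the function $f$ vanishes outside $\langle y\rangle$, and
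\[
f(jy)=c\zeta^j\qquad\text{for }0<j<n.
\]
\end{defn}

For such data, the Hermitian condition reads $c\zeta^n=\bar c$. If we order $\langle y\rangle$ as $0,y,\ldots,(n-1)y$, then $M_f[\langle y\rangle]$ is conjugate by $\diag(\zeta^j)$ to
\begin{equation}\label{eq:geometric}
\begin{pmatrix}
f(0)&\bar c&\cdots&\bar c\\
c&f(0)&\ddots&\vdots\\
\vdots&\ddots&\ddots&\bar c\\
c&\cdots&c&f(0)
\end{pmatrix}.
\end{equation}
All principal submatrices of (\ref{eq:geometric}) of a given order coincide.

Principal minors do not determine cuts in general. They do detect those that are subgroups.

\begin{prop}\label{prop:transfer}
Let $K\subsetneq G$ be a subgroup.
\begin{enumerate}
\item If $\rk M_f[G\setminus K,K]\leq1$, then a twist of $f$ is split along $K$.
\item If $f$ is split along $K$ and $g\approx f$, then a twist of $g$ is split along $K$.
\end{enumerate}
\end{prop}

\begin{proof}
In (1), the functions $\kappa\mapsto f(t+\kappa)$ with $t\notin K$ span a translation-invariant subspace of $\C^K$ of dimension at most one. Hence $f(t+\kappa)=\psi(\kappa)f(t)$ for a character $\psi$ of $K$ that does not depend on $t$. We twist by an extension of $\bar\psi$ to $G$.

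For (2), let $A=M_f[K]$ and $B=M_g[K]$. For $t\notin K$, let $a_t=M_f[K,\{t\}]$ and $b_t=M_g[K,\{t\}]$. Each $a_t$ is a constant vector, so $Aa_t=\mu a_t$ with $\mu=\sum_{\kappa\in K}f(\kappa)\in\R$. For large real $s$, consider the Hermitian matrices indexed by $t,t'\notin K$ with entries
\[
f(t-t')-a_t^*(s+A)^{-1}a_{t'}\qquad\text{and}\qquad g(t-t')-b_t^*(s+B)^{-1}b_{t'}.
\]
They are the Schur complements that arise after adding $s$ to the diagonal entries indexed by $K$. Since $f\approx g$, they have equal principal minors. In particular, their diagonals agree, and so do the absolute values of their entries.

The diagonals give $b_t^*(s+B)^{-1}b_t=\|a_t\|^2/(s+\mu)$. By the spectral theorem, $Bb_t=\mu b_t$ and $\|b_t\|=\|a_t\|$. The other entries now give
\[
|(s+\mu)g(t-t')-b_t^*b_{t'}|^2=|(s+\mu)f(t-t')-a_t^*a_{t'}|^2.
\]
This is an identity of polynomials in the real variable $s$. At $s=-\mu$, it yields
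\[
|b_t^*b_{t'}|=|a_t^*a_{t'}|=\|a_t\|\,\|a_{t'}\|=\|b_t\|\,\|b_{t'}\|.
\]
By the equality case of the Cauchy--Schwarz inequality, the vectors $b_t$ span a space of dimension at most one. So (1) applies to $g$.
\end{proof}

The next proof adapts the method of atoms from the study of connectivity of Cayley graphs~\cite{Ham84}. The uncrossing of cuts is as in~\cite{Cun82}.

\begin{prop}\label{prop:types}
Let $f$ be connected and $|G|\geq3$. Then a twist of $f$ is of one of the following types:
\begin{enumerate}
\item[(a)] $|G|\geq4$ and its matrix has no cut,
\item[(b)] it is geometric with $\langle y\rangle=G$,
\item[(c)] it is split along a subgroup $0\neq K\neq G$, and either $K$ is a cut of minimum size or the function is real on $K$.
\end{enumerate}
\end{prop}

\begin{proof}
If $|G|=3$, then $f$ is of type (b) with $\zeta=f(2y)/f(y)$. So we may assume that $|G|\geq4$ and that $M_f$ has a cut.

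Put $\rho(X)=\rk M_f[G\setminus X,X]$. This function is invariant under translation and complementation, and $\rho(X)\geq1$ for $\varnothing\neq X\neq G$ because $f$ is connected. The number $\rho(X)+|X|$ is the dimension of the span of the unit vectors $\delta_x$ and their images $M_f\delta_x$ for $x\in X$. Hence $\rho$ is submodular. Applying this to the pairs $X,Y$ and $X,G\setminus Y$ gives
\begin{equation}\label{eq:submodular}
\begin{aligned}
\rho(X\cap Y)+\rho(X\cup Y)&\leq\rho(X)+\rho(Y),\\
\rho(X\setminus Y)+\rho(Y\setminus X)&\leq\rho(X)+\rho(Y).
\end{aligned}
\end{equation}

Let $X$ be a cut of minimum size with $0\in X$. Then $|X|\leq|G|/2$. If $X$ is a subgroup, Proposition~\ref{prop:transfer} gives type (c). Otherwise, there is $x\in X$ such that $Y=X+x$ differs from $X$. Since $x\in X\cap Y$, all four sets on the left of (\ref{eq:submodular}) are nonempty and proper, so $\rho$ equals $1$ on each. By minimality, $X\cap Y$ and $X\setminus Y$ are singletons. Thus $X=\{0,y\}$, where $y$ has order at least $3$.

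The columns $(f(a))_{a\notin X}$ and $(f(a-y))_{a\notin X}$ are linearly dependent and not both zero. They have equal norms because $|f(y)|=|f(-y)|$. Therefore, for some $\zeta$ with $|\zeta|=1$,
\begin{equation}\label{eq:step}
f(a)=\zeta f(a-y)\qquad\text{for all }a\notin\{0,y\}.
\end{equation}
If $K=\langle y\rangle$ equals $G$, this is type (b). If not, then (\ref{eq:step}) gives $\rho(K)\leq1$, and we may twist $f$ so that it is split along $K$. Relation (\ref{eq:step}) persists with a new value of $\zeta$. This value is $1$, since $f$ does not vanish identically outside $K$. Hence $f$ is constant on $K\setminus\{0\}$. Being Hermitian, it is real on $K$.
\end{proof}

\begin{prop}\label{prop:inner}
Let $f$ be connected and of type (c) with subgroup $K$. If $g\approx f$ is split along $K$, then $g|_K=f|_K$ or $g|_K=\bar f|_K$.
\end{prop}

\begin{proof}
Choose $t\notin K$ with $f(t)\neq0$. Applying (\ref{eq:triangle}) to the indices $\kappa,0,t$ gives $\re g=\re f$ on $K$. If $f$ is real on $K$, then $|g|=|f|$ implies $g|_K=f|_K$.

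Otherwise, $|K|\geq3$ and $K$ is a cut of minimum size. The matrix $M=M_f[K\cup\{t\}]$ has order at least $4$, and its row $t$ is constant and nonzero on $K$. In particular, $M$ is irreducible. Suppose that it has a cut $Y$. Passing to the complement if necessary, we have $t\notin Y$, so $Y\subsetneq K$. Every row of $M[(K\cup\{t\})\setminus Y,Y]$ is a multiple of row $t$ and is therefore constant. The rows of $M_f[G\setminus K,Y]$ are constant as well. So $Y$ is a cut of $M_f$ smaller than $K$, a contradiction.

By Theorem~\ref{thm:loewy}, $M_g[K\cup\{t\}]$ or its transpose equals $DMD^{-1}$. In both cases, comparing the rows $t$ shows that $D$ is constant on $K$, which proves the claim.
\end{proof}

\section{Switchings}\label{sec:switchings}

\noindent We first express Definition~\ref{def:switch} in terms of $f=\widehat V$. Translations of $V$ correspond to twists of $f$. Subgroups $\Gamma\subseteq L\subseteq\Z^d$ correspond to their annihilators $K\subseteq G$, and $G/K$ is the dual of $L/\Gamma$.

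The potential $V$ is constant on all cosets other than $L$ exactly when it is the sum of an $L$-periodic function and a function supported on $L$. Equivalently, $f$ is the sum of a function supported on $K$ and a $K$-periodic function, that is, $f$ is split along $K$. In this case,
\begin{equation}\label{eq:dictionary}
V(x)=\sum_{\kappa\in K}f(\kappa)e(\kappa\cdot x)+
\begin{cases}
|K|\sum_{\alpha\in G/K}f_K(\alpha)e(\alpha\cdot x)&\text{if }x\in L,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The first sum is constant on $L$. Hence a reflection switching keeps $f|_K$ and replaces $f_K$ by $\overline{f_K}$.

Suppose that $f_K$ is geometric with data $(y,c,e(\theta))$ and $c\notin\R$, so that $n\theta\notin\Z$. With $\omega=e(\theta+y\cdot x)$, the second sum in (\ref{eq:dictionary}) is
\begin{equation}\label{eq:cot}
\sum_{j=1}^{n-1}c\,\omega^j=\frac{\bar c-c\omega}{\omega-1}=-\re c-(\im c)\cot\pi(\theta+y\cdot x).
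\end{equation}
For given $\theta$, the admissible values of $c$ are the nonzero real multiples of $e(-n\theta/2)$, so $\im c$ can be any nonzero real number. Moreover, every homomorphism $\ell\colon L/\Gamma\to\R/\Z$ has the form $\ell(x)=y\cdot x$. A cotangent switching with $\gamma=0$ or $n\leq2$ does nothing. Every other one therefore keeps $f|_K$ and replaces the data $(y,c,\zeta)$ of $f_K$, where $c\notin\R$, by $(uy,c,\zeta)$.

We take these descriptions as the definition of switchings along $K$ for Hermitian functions on any finite abelian group. They are reversible and preserve the value at $0$.

\begin{prop}\label{prop:sound}
If $g$ arises from $f$ by a switching, then $g\approx f$.
\end{prop}

\begin{proof}
We first note that $g_K\approx f_K$. For a reflection switching, the two matrices are transposes of each other. For a cotangent switching, both are block diagonal with respect to the cosets of $\langle y\rangle=\langle uy\rangle$. By (\ref{eq:geometric}), a principal minor of a block depends only on its order and on $c$.

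Next we use a block computation of the kind familiar from compositions of graphs~\cite{Sch74}. Let $J$ be the incidence matrix between elements of $G$ and cosets of $K$. Let $B$ be block diagonal with blocks $B_C=\diag(z_a)_{a\in C}+M_f[C]$ for $C\in G/K$. It depends only on $z$ and $f|_K$, and
\[
\diag(z)+M_f=B+JM_{f_K}J^T.
\]
If $B$ is invertible, then $J^TB^{-1}J$ is diagonal with entries $r_C=\mathbf 1^TB_C^{-1}\mathbf 1$. Hence
\begin{align*}
\det(\diag(z)+M_f)&=\det B\cdot\det\bigl(I+\diag(r_C)M_{f_K}\bigr)\\
&=\det B\sum_{S\subseteq G/K}\det M_{f_K}[S]\prod_{C\in S}r_C.
\end{align*}
The last expression is the same for $f$ and $g$.
\end{proof}

\begin{thm}\label{thm:classes}
Any two members of an $\approx$-class on $G$ are related by twists and switchings. Up to twists, the class has at most $\varphi(|G|)$ members.
\end{thm}

\begin{proof}
We use induction on $|G|$. If $|G|\leq2$, all functions are real, and $f(0)=g(0)$ together with $|f|=|g|$ shows that $g$ is a twist of $f$.

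All members of a class have the same support. If it generates a proper subgroup $G_0$, we apply the induction hypothesis to $G_0$. This suffices because characters of $G_0$ extend to $G$, switchings on $G_0$ remain switchings after extension by zero, and $\varphi(|G_0|)\leq\varphi(|G|)$. So we may assume that $|G|\geq3$ and that all members are connected. Proposition~\ref{prop:types} leaves three cases.

First, suppose that the class contains a function $f$ of type (a), and let $g\approx f$. By Theorem~\ref{thm:loewy}, after possibly replacing $g$ by $\bar g$, there are nonzero numbers $d_a$ with $g(a-b)=d_af(a-b)/d_b$. The elements $s\in G$ for which $d_{b+s}/d_b$ is independent of $b$ form a subgroup. It contains the support of $f$, so it is $G$. Hence $\chi(s)=d_s/d_0$ is a character and $g=\chi f$. Complex conjugation is the reflection switching along $0$, and there are at most $2\leq\varphi(|G|)$ members up to twists.

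Second, suppose that the class contains a function $f$ of type (c) with subgroup $K$, and let $g\approx f$. By Proposition~\ref{prop:transfer}, we may twist $g$ so that it is split along $K$. The principal submatrices of $M_f$ and $M_g$ on a transversal of $K$ are $M_{f_K}+f(0)I$ and $M_{g_K}+f(0)I$. Thus $g_K\approx f_K$, and by induction, twists and switchings on $G/K$ lead from $f_K$ to $g_K$.

These operations lift to $G$. Indeed, for $h$ on $G/K$ with $h(0)=0$, let $h^\sharp$ be the function that equals $f$ on $K$ and is split along $K$ with quotient $h$. A twist of $h$ by a character of $G/K$ twists $h^\sharp$ by its pullback. If $h$ is split along $K'/K$, then $h^\sharp$ is split along $K'$ with the same quotient on $G/K'$. So a switching of $h$ along $K'/K$ induces a switching of $h^\sharp$ along $K'$.

In this way, we reach the function that equals $f$ on $K$ and $g$ outside $K$. By Proposition~\ref{prop:inner}, it remains at most to conjugate its values on $K$. This is done by the reflection switchings along $0$ and along $K$. As for the count, twists by characters of $G/K$ do not affect $g|_K$, and they leave at most $\varphi(|G/K|)$ choices for $g_K$. There are at most two choices for $g|_K$, and only one if $|K|=2$. The total is at most $\varphi(|K|)\varphi(|G/K|)\leq\varphi(|G|)$.

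Third, suppose that neither case occurs. Twists of geometric functions are geometric, so every member is of type (b). Let $f$ and $g$ have data $(y,c,\zeta)$ and $(y',c',\zeta')$, and put $n=|G|$. Then $|c|=|c'|$. By (\ref{eq:geometric}), the two sides of (\ref{eq:triangle}) are $|c|^2\re c$ and $|c'|^2\re c'$ for any three distinct indices. Hence $c'\in\{c,\bar c\}$. Since $g$ also has the data $(-y',\overline{c'},\overline{\zeta'})$, we may assume that $c'=c$. Then $(\zeta')^n=\bar c/c=\zeta^n$, and a twist of $g$ makes $\zeta'=\zeta$.

If $c$ is real, then $\zeta^n=1$, and both functions are twists of one that equals $c$ on $G\setminus\{0\}$. Otherwise, they differ by a cotangent switching along $0$. In both cases, $g$ is determined up to a twist by the generator $y'$, for which there are $\varphi(n)$ choices.
\end{proof}

Proposition~\ref{prop:sound} and Theorem~\ref{thm:classes} show that conditions (\ref{c:poly}) and (\ref{c:switch}) are equivalent. This completes the proof of Theorem~\ref{thm:main}.

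\section{Isospectral families}\label{sec:families}

\noindent Principal minors are homogeneous, so $P_V=P_W$ implies $P_{\lambda V}=P_{\lambda W}$ for all $\lambda\in\R$. Switching equivalent potentials are therefore Floquet isospectral for every hopping and every coupling. They also satisfy $|\widehat V|=|\widehat W|$, so switchings preserve nondegeneracy.

\begin{proof}[Proof of Theorem~\ref{thm:families}]
For (1), recall that $G\cong Q$. Suppose first that the exponent $n$ of $G$ is not in $\{1,2,3,4,6\}$. Then $G$ has a cyclic quotient $G/K$ of order $n$, and there is a unit $u\not\equiv\pm1$ modulo $n$. Let $f$ be split along $K$ and equal to $1$ on $K$, and let $f_K$ be geometric with $\langle y\rangle=G/K$ and $c\notin\R$. Then $f$ has no zeros. Let $g$ result from the cotangent switching by $u$.

Suppose that $g=\chi f$ or $g=\chi\bar f$. Then $\chi$ is trivial on $K$, so it corresponds to a translation by an element of $L$. By (\ref{eq:cot}) and the injectivity of the cotangent modulo $\pi$, there is $x_0\in L$ with $u\,y\cdot x=y\cdot(\pm x+x_0)$ in $\R/\Z$ for all $x\in L$. This gives $u\equiv\pm1$, a contradiction.

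If the exponent is in $\{1,2,3,4,6\}$, then $|2G|\geq4$ forces $G$ to have $(\Z/3)^2$ or $(\Z/4)^2$ as a direct summand. So there are a subgroup $K$ and elements $\kappa\in K$ and $t\in G$ with $2\kappa\neq0$ and $2t\notin K$. Fix an irrational number $\theta$. Let $f=e(\theta)$ on $\{\kappa\}\cup(t+K)$, let $f=e(-\theta)$ on the negative of this set, and let $f=1$ elsewhere. This function is Hermitian, has no zeros, and is split along $K$. Let $g$ result from the reflection switching along $K$. Neither $g(t)/f(t)$ nor $g(\kappa)/\bar f(\kappa)$ is a root of unity, so $g$ is not a twist of $f$ or $\bar f$.

For (2), put $p=p_1\cdots p_d$ and $L_j=p_1^j\Z\oplus\cdots\oplus p_d^j\Z$, so that $\Gamma=L_m$. The group $Q$ is cyclic of order $p^m$, and $L_j/\Gamma=p^jQ$. We partition $\Z^d$ into cells, namely $\Gamma$ and the cosets of $L_j$ contained in $L_{j-1}\setminus L_j$ for $1\leq j\leq m$. Let $V$ be constant on cells, with different values on different cells. If its value on $\Gamma$ is large enough, then $V$ is nondegenerate. For $\sigma\in\{\pm1\}^m$, let $V^\sigma=V$ on $\Gamma$ and
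\begin{equation}\label{eq:signs}
V^\sigma(x)=V(\sigma_jx)\qquad\text{for }x\in L_{j-1}\setminus L_j.
\end{equation}
Each $V^\sigma$ is constant on the cosets of $L_j$ other than $L_j$, and the reflection switching along $L_j$ changes the signs $\sigma_{j+1},\ldots,\sigma_m$. Hence all $V^\sigma$ are switching equivalent.

Suppose that $V^\sigma(x)=V^\tau(Ax+b)$ with $A\in\mathrm{GL}_d(\Z)$ and $b\in\Z^d$. Comparing the level sets of the value $V(0)$ gives $b\in\Gamma$ and $A\Gamma=\Gamma$. So $A$ acts on the cyclic group $Q$ as multiplication by a unit $u$. Comparing values on $L_{j-1}\setminus L_j$ gives $u\equiv\sigma_j\tau_j$ modulo $p$ for every $j$. Since $p\geq3$, we obtain $\tau=\pm\sigma$. The potentials with $\sigma_1=1$ form the required family.

For (3), let $L_j=3^j\Z^d$ for all $j\geq0$. The cells are now $\{0\}$ and the cosets of $L_j$ in $L_{j-1}\setminus L_j$ for $j\geq1$. Let $V(0)=0$, and give the other cells pairwise different positive values, those in $L_{j-1}\setminus L_j$ being less than $2^{-j}$. For infinite sequences $\sigma$ of signs, define $V^\sigma$ by $V^\sigma(0)=0$ and (\ref{eq:signs}).

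Let $V_m^\sigma$ equal $0$ on $L_m$ and $V^\sigma$ elsewhere. These potentials are $L_m$-periodic and converge uniformly to $V^\sigma$. For fixed $m$, they are switching equivalent as in (2). The density of states of $H=T_\varepsilon+\lambda V^\sigma$ assigns to a continuous function $\phi$ the mean of the diagonal entries of $\phi(H)$ over large cubes. Since $\phi(H)$ depends continuously on $H$ in norm, it is the limit of the densities of states of the periodic approximants. Hence it does not depend on $\sigma$.

Finally, $V^\tau$ extends to a continuous function on the $3$-adic completion $\Z_3^d$ that vanishes only at $0$, and its hull consists of the functions $V^\tau(\,\cdot+\omega)$ with $\omega\in\Z_3^d$. If the hulls of $V^\sigma$ and $V^\tau$ are related by $A\in\mathrm{GL}_d(\Z)$, then $V^\sigma(x)=V^\tau(Ax+\omega)$ for some $\omega$. Taking $x=0$ gives $\omega=0$. Comparing values on $L_{j-1}\setminus L_j$ gives $A\equiv\sigma_j\tau_jI$ modulo $3$ for every $j$. Thus $\tau=\pm\sigma$, and the sequences with $\sigma_1=1$ give the required continuum.
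\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
The bound is part of Theorem~\ref{thm:classes}. If $Q$ is cyclic, choose an injective homomorphism $\ell\colon Q\to\R/\Z$ and an irrational number $\theta$. As $u$ ranges over the units modulo $N$, the potentials $\cot\pi(\theta+u\ell(x))$ are distinct and switching equivalent. Each takes the value $\cot\pi\theta$ exactly on $\Gamma$, so no two are translates of each other.

If $|2Q|\geq4$, then the proof of Theorem~\ref{thm:families}(1) gives a switching that is not a combination of translation and inversion. Let $|2G|\leq3$, and let $f$ be split along $K$. Every element of $G/K$ has order $1$, $2$, $3$, $4$, or $6$. So a cotangent switching has $u\equiv\pm1$ and is either trivial or a reflection switching. Moreover, the subgroup $2K$ of $2G$ is $0$ or $2G$. If $2K=0$, then $f$ is real on $K$, and the reflection switching gives $\bar f$. If $2K=2G$, then $G/K$ has exponent at most $2$, so $f_K$ is real and the reflection switching gives $f$.
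\end{proof}

\end{document}
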